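\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\newcommand\C{\mathbf C}
\newcommand\Z{\mathbf Z}
\newcommand\X{\mathbb X}
\newcommand\K{\mathcal K}
\newcommand\cO{\mathcal O}
\newcommand\E{\mathcal E}
\newcommand\R{\mathcal R}
\newcommand\J{\mathcal J}
\newcommand\h{\mathfrak h}
\newcommand\w{\mathbf w}
\newcommand\tr{\triangleright}
\newcommand\Hv{H_{\mathrm{vec}}}
\newcommand\Ht{H_{\mathrm{tor}}}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\St{St}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\Alt{Alt}
\DeclareMathOperator\spe{sp}
\DeclareMathOperator\rk{rk}
\renewcommand\labelenumi{(\roman{enumi})}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

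\begin{document}
\title{A presentation of the Hall algebra of a weighted projective curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kapranov identified a subalgebra of the Hall algebra of the projective line over a finite field with a half of $U_v(\widehat{\mathfrak{sl}}_2)$. We determine the whole Hall algebra, and its Drinfeld double, for a curve of any genus with any weights. The double is a quantum loop algebra whose vertices come from the cusp forms and from the weighted points. Its positive half is defined by explicit quadratic and cubic relations. As a consequence, Schiffmann's embedding conjecture holds for every weighted projective line.
\end{abstract}
\begingroup\small
\begin{center}\bfseries R\'esum\'e\end{center}
\begin{quotation}
Nous pr\'esentons par g\'en\'erateurs et relations le double de Drinfeld de l'alg\`ebre de Hall d'une courbe projective \`a poids sur un corps fini, sans restriction sur le genre ni sur les poids. Nous en d\'eduisons la conjecture de plongement de Schiffmann pour toutes les droites projectives \`a poids.
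\end{quotation}
\endgroup

\section*{Introduction}

Kapranov \cite{Kap} discovered that the Hall algebra of coherent sheaves on a curve over $\mathbf F_q$ resembles a quantum affine algebra in Drinfeld's loop realization. For the projective line he obtained an isomorphism between a subalgebra of the Hall algebra and a positive part of $U_v(\widehat{\mathfrak{sl}}_2)$, where $v=\sqrt q$. Baumann and Kassel \cite{BK} gave an elementary proof. The theorem has since been extended in two directions.

The first is to attach weights to some points of the line. The weights define a star-shaped Kac--Moody algebra $\mathfrak g$. Schiffmann \cite{Sch2} mapped a positive part of the quantum loop algebra $U_v(L\mathfrak g)$ to the Hall algebra, and proved injectivity when $\mathfrak g$ is of finite or affine type. He conjectured injectivity for all weights \cite[\S4.6]{Sch3}. Dou, Jiang and Xiao \cite{DJX} extended the map to the Drinfeld doubles; see also \cite{BS2}. To our knowledge the wild case has remained open.

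The second is to raise the genus. Kapranov, Schiffmann and Vasserot \cite{KSV} realized the Hall algebra of vector bundles on an unweighted curve as a shuffle algebra generated by cusp forms. Fratila \cite{Fra} described the whole Hall algebra of an elliptic curve. In any genus, Negu\c t, Sala and Schiffmann \cite{NSS} presented the subalgebra generated by the \emph{absolutely} cuspidal eigenforms. For weighted curves, Lin \cite{Lin} gave a shuffle description of the spherical subalgebra.

Our aim is to remove the restrictions on the genus, on the weights and on the subalgebra simultaneously. Theorem~\ref{th:main} presents the Drinfeld double of the whole Hall algebra of any weighted curve. There is one vertex for each twist class of cuspidal representations having suitable parahoric fixed vectors, and a chain of $p-1$ vertices for each point of weight $p$. The edges between cuspidal vertices are the zeros of Rankin--Selberg $L$-functions. Corollary~\ref{co:curve} completes the presentation of \cite{NSS}, and Corollary~\ref{co:line} settles Schiffmann's conjecture.

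Section~\ref{se:hall} sets up the Hall algebra and its double. In Section~\ref{se:cusp} we attach Drinfeld currents to cusp forms, ramified or not, and compute their structure functions by means of Lafforgue's theorem. Section~\ref{se:rel} is purely algebraic: it finds all relations between currents with such structure functions. Section~\ref{se:link} contains the main theorem and its consequences.

\section{Hall algebras of weighted curves}\label{se:hall}

\subsection{Initial data}
Let $X$ be a smooth, projective, geometrically connected curve of genus $g$ over $\mathbf F_q$. For a closed point $x$ of degree $d_x$, put $q_x=q^{d_x}$ and $v_x=v^{d_x}$. Choose weights $p_x\geq1$, almost all equal to $1$, and let $\X$ be the root stack obtained by extracting a $p_x$-th root of each $x$. Coherent sheaves on $\X$, also called parabolic coherent sheaves, form a hereditary category with finite $\Hom$ and $\Ext$ groups (see \cite{Lin}). If $X=\mathbf P^1$ and all points with $p_x>1$ are rational, $\X$ is a \emph{weighted projective line}.

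Every sheaf is the direct sum of a vector bundle and a torsion sheaf. The torsion sheaves supported at $x$ are the nilpotent representations of the cyclic quiver with $p_x$ vertices over the residue field. The simple ones are $S_{x,j}=\cO(jx/p_x)/\cO((j-1)x/p_x)$, for $j\in\Z/p_x$. Near $x$, a bundle is a sum of line bundles $\cO((s-1)x/p_x)$, $1\leq s\leq p_x$. Their multiplicities $n_{x,s}$ form its \emph{type} at $x$.

The \emph{class} $|M|$ of a sheaf records its rank $n$, the degree of its direct image on $X$, and its types, all extended additively. Let $J=\{(x,j)\mid1\leq j<p_x\}$. The classes generate a lattice $\K$ with a basis consisting of $|\cO|$, the class $\delta$ of rank $0$, degree $1$ and zero types, and the $\alpha_{x,j}=|S_{x,j}|$ for $(x,j)\in J$. The Euler form $\langle\ ,\ \rangle=\dim\Hom-\dim\Ext^1$ is defined on $\K$, and its symmetrization is
\begin{equation}\label{eq:euler}
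\beta\cdot\beta'=(2-2g)nn'+\sum_xd_x\Bigl(\sum_sn_{x,s}n'_{x,s}-nn'\Bigr).
\end{equation}
The \emph{weight} of a class is its component along the $\alpha_{x,j}$. It is \emph{positive} if it is a non-zero combination with non-negative coefficients, and \emph{negative} if its opposite is positive. For a $\K$-graded space $A$, we write $A_>$ and $A_<$ for the sums of the components of positive and of negative weight.

\subsection{The Hall algebra and its double}
The Hall algebra $H$ has a $\C$-basis of isomorphism classes, with product
\[
[M][N]=v^{\langle M,N\rangle}\sum_{[E]}\phi^E_{MN}[E].
\]
Here $\phi^E_{MN}$ counts the subobjects of $E$ isomorphic to $N$ with quotient isomorphic to $M$. Bundles and torsion sheaves span subalgebras $\Hv$ and $\Ht$, and $H=\Hv\otimes\Ht$. Green's form is the positive definite Hermitian form, linear in its first argument, with $([M],[N])=\delta_{MN}/|\Aut M|$. We write $b\mapsto\sum b'\otimes b''$, with homogeneous $b'$ and $b''$, for the adjoint of the product. Adjoin elements $K_\beta$, $\beta\in\K$, with $K_\beta K_{\beta'}=K_{\beta+\beta'}$ and $K_\beta b=v^{\beta\cdot|b|}bK_\beta$. By Green's theorem, $\Delta(b)=\sum b'K_{|b''|}\otimes b''$ and $\Delta(K_\beta)=K_\beta\otimes K_\beta$ define a topological bialgebra.

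The reduced Drinfeld double $D$ is generated by the $K_\beta$ and two copies $H^\pm$ of $H$. We identify $H^+$ with $H$ and take $a\mapsto a^-$ antilinear. The relations are $K_\beta a^-=v^{-\beta\cdot|a|}a^-K_\beta$ and
\begin{equation}\label{eq:cross}
\sum(b',a'')\,a'^-K_{-|a''|}\,b''^+=\sum(b'',a')\,b'^+K_{|b''|}\,a''^-.
\end{equation}
These sums are finite, and $D=H^+\otimes\C[\K]\otimes H^-$; see \cite[Appendix B]{BS1} or \cite[\S2]{BP}. We grade $D$ by giving $a^\pm$ the class $\pm|a|$ and $K_\beta$ the class $0$. It has an antilinear involutive automorphism $\omega$ with $\omega(a^\pm)=a^\mp$ and $\omega(K_\beta)=K_{-\beta}$. The element $C=K_\delta$ is central, and we put $R=\C[C^{\pm1}]$.

The subalgebra $L=\Ht^+\otimes\C[\K]\otimes\Ht^-$ is a Hopf algebra, with $\Delta(a^-)=\sum a''^-\otimes a'^-K_{-|a''|}$. Its antipode is denoted by $\mathsf S$. Let $H_x$ be the Hall algebra of torsion sheaves at $x$, and $B_x$ the Hopf algebra generated by $H_x$ and the $K_{\pm|S_{x,j}|}$.

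\subsection{Torsion sheaves}
The next proposition provides finite-dimensional subspaces $\h_r\subset\Ht$ of class $r\delta$, $r\geq1$. Let $d\geq1$ and $\alpha\in\K$, and let $\lambda=(\lambda_r)\in\prod\h_r$ satisfy $\lambda_r=0$ unless $d\mid r$. Define $\theta_r$ by $\sum\theta_ru^r=\exp(\sum\lambda_ru^r)$, with $\theta_r=0$ for $r<0$. A \emph{current with data} $(d,\alpha,\lambda)$ is a family $(e_k)_{k\in d\Z}$ in $D$, of classes $\alpha+k\delta$, such that, with $f_k=\omega(e_k)$ and for all $h\in\h_r$,
\begin{gather}
[h^+,e_k]=(h,\lambda_r)\,e_{k+r},\qquad[h^-,e_k]=-(\lambda_r,h)\,C^{-r}e_{k-r},\label{eq:he}\\
[e_k,f_l]=\theta^-_{l-k}K_{-\alpha-k\delta}-\theta^+_{k-l}K_{\alpha+l\delta}.\label{eq:ef}
\end{gather}
We put $e(z)=\sum e_kz^{-k}$.

For a simply laced Cartan matrix $(a_{ij})$, Drinfeld's relations between the positive generators are the following. If $a_{ij}=0$, the $e_{i,k}$ commute with the $e_{j,l}$. Otherwise
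\begin{equation}\label{eq:drin}
(y-v^{a_{ij}}z)\,e_i(y)e_j(z)=(v^{a_{ij}}y-z)\,e_j(z)e_i(y).
\end{equation}
If $a_{ij}=-1$, there is also the Serre relation
\begin{equation}\label{eq:serre}
e_{i,k}e_{i,k'}e_{j,l}-(v+v^{-1})\,e_{i,k}e_{j,l}e_{i,k'}+e_{j,l}e_{i,k}e_{i,k'}+(k\leftrightarrow k')=0.
\end{equation}

\begin{proposition}\label{pr:tube}
There are subspaces $\h_{x,m}\subset H_x$ of dimension $p_x$ and class $md_x\delta$ ($m\geq1$) with the properties below, where $\h_r=\bigoplus_{md_x=r}\h_{x,m}$ and $\h=\bigoplus\h_r$.
\begin{enumerate}
\item The space $\h$ freely generates a commutative algebra $\C[\h]$, and
\[
\Ht=\C[\h]+(\Ht)_>\Ht+\Ht(\Ht)_<.
\]
For $h\in\h$, one has $\sum h'\otimes h''\in h\otimes1+1\otimes h+(\Ht)_<\otimes(\Ht)_>$.
\item For each $j\in J$ lying over $x$, there is a current $(e_{j,k})$ in $L$ with data $(d_x,\alpha_j,\lambda_j)$, such that $e_{j,0}\in\C^\times[S_j]$, $f_{j,-d_x}\in B_x$ and $\lambda_{j,md_x}\in\h_{x,m}$. One has $[e_{i,k},f_{j,l}]=0$ for $i\neq j$. Currents over different points commute. Those over $x$ satisfy Drinfeld's relations of type $A_{p_x-1}$ in the variables $y^{d_x},z^{d_x}$ with parameter $v_x$, and
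\[
(\lambda_{i,md_x},\lambda_{j,md_x})=(v_x^{ma_{ij}}-v_x^{-ma_{ij}})/m.
\]
\item Let $L^+$ be the $R$-algebra generated by the $e_{j,k}$, let $L^-=\omega(L^+)$, and let $L^0=\C[\h]^+\otimes\C[\K]\otimes\C[\h]^-$. Then $L=L^+\otimes_RL^0\otimes_RL^-$.
\item One has $\Delta(e_{j,k})\in e_{j,k}\otimes1+L\otimes L^+_>$.
\end{enumerate}
\end{proposition}

Note that (i) and \eqref{eq:cross} give
\begin{equation}\label{eq:heis}
[h_1^+,h_2^-]=(h_1,h_2)(C^{-r}-C^r)\qquad(h_1\in\h_r,\ h_2\in\h).
\end{equation}

\begin{proof}
These are known results, and we only give the dictionary. The algebra $\Ht$ is the tensor product of the $H_x$. Each $H_x$ is the tensor product of $U^+_{v_x}(\widehat{\mathfrak{sl}}_{p_x})$, generated by the simple sheaves, and of a polynomial algebra on central primitive elements $c_m$ of class $md_x\delta$ orthogonal to it \cite{Sch1,Hub}. For $p_x=1$ only the second factor is present \cite{Mac}. So the double of $H_x$ is generated by $U_{v_x}(\widehat{\mathfrak{sl}}_{p_x})$, with central element $C_x=C^{d_x}$, and a Heisenberg algebra commuting with it. Take Drinfeld's generators $x^\pm_{j,m}$, $h_{j,m}$ as in \cite{Beck}. With $\kappa=v_x-v_x^{-1}$, put
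\begin{equation}\label{eq:dict}
e_{j,md_x}=\kappa^{1/2}x^+_{j,m},\quad f_{j,md_x}=-\kappa^{1/2}x^-_{j,-m},\quad\lambda^\pm_{j,md_x}=\pm\kappa\,C_x^{\pm m/2}h_{j,\pm m}.
\end{equation}
Let $\h_{x,m}$ be spanned by $c_m$ and the $\lambda_{j,md_x}$.

The involution $\omega$ commutes with the braid operators up to scalars on weight spaces \cite[37.2.4]{Lus}. So it sends $x^+_{j,m}$ to $ab^mx^-_{j,-m}$ for constants $a,b$, and the positivity of Green's form gives $a<0<b$. After rescaling Drinfeld's generators we therefore have $f_{j,k}=\omega(e_{j,k})$. Drinfeld's relations then become \eqref{eq:he}, \eqref{eq:ef}, \eqref{eq:heis} and (ii). The Poincar\'e--Birkhoff--Witt theorem \cite{Beck,BCP} gives (iii) and the first half of (i).

Finally, $\Delta$ is conjugate, by a series in $1+L_<\mathbin{\widehat\otimes}L^+_>$, to Drinfeld's coproduct \cite[Proposition 3.8]{EKP}; see also \cite{Dam}. For the latter, $\h$ is primitive up to powers of $C$, and $e_j(z)$ is sent to $e_j(z)\otimes1$ plus terms in $L^0\otimes L^+_>$. This gives (iv) and the second half of (i).
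\end{proof}

\begin{lemma}\label{le:riesz}
Let $\chi$ be a linear form on $\Ht$ that vanishes on $(\Ht)_>\Ht+\Ht(\Ht)_<$. Suppose that its restriction to $\C[\h]$ is the character with $\chi(h)=(h,\lambda_r)$ for $h\in\h_r$. Then $\chi(a)=(a,\sum_r\theta_r)$ for all $a$.
\end{lemma}
\begin{proof}
By Proposition~\ref{pr:tube}(i), $\C[\h]$ is orthogonal to $(\Ht)_>\Ht+\Ht(\Ht)_<$. Also, Green's form on $\C[\h]$ is a Hopf pairing for the coproduct in which $\h$ is primitive. Pairing with the group-like element $\exp(\sum\lambda_r)$ is thus a character, equal to $\chi$ on $\h$.
\end{proof}

\subsection{Vector bundles}
We view elements of $\Hv$ as finitely supported functions on bundles. Let $\mathfrak m\subset\Hv$ be the part of positive rank, and $V\subset\mathfrak m$ the orthogonal complement of $\mathfrak m^2$. Since $(b,[E_1][E_2])$ is proportional to the sum of $b$ over $\Ext^1(E_1,E_2)$, this is the space of cuspidal functions.

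The algebra $L$ acts on $D$ by $a\tr b=\sum a_{(1)}b\,\mathsf S(a_{(2)})$, and
\begin{equation}\label{eq:smash}
ab=\sum(a_{(1)}\tr b)\,a_{(2)},\qquad ba=\sum a_{(2)}\,(\mathsf S^{-1}(a_{(1)})\tr b).
\end{equation}
For unweighted curves, (i)--(iii) below go back to \cite{Kap,KSV}.

\begin{lemma}\label{le:vec}
\begin{enumerate}
\item $\Hv$ is stable under $L\,\tr$. A torsion sheaf $T$ acts by the Hecke operator
\begin{equation}\label{eq:hecke}
([T]\tr b)(E)=\sum_{E'\subset E,\ E/E'\simeq T}v^{\langle T,E'\rangle}b(E').
\end{equation}
For $a\in\Ht$, let $a^*$ be the adjoint of the operator $a\,\tr$. Then
\begin{equation}\label{eq:dual}
b\,a^-=\sum a'^-K_{-|a''|}\,(a''^*b)\qquad(b\in\Hv).
\end{equation}
\item $V$ generates $\Hv$ and is stable under $L\,\tr$.
\item For $a,b\in\Hv$, define $\Theta(b,a)\in\Ht$ by $(\Theta(b,a),[T])=(b,[T]\tr a)$. If $a,b\in V$ are homogeneous, then
\[
[b^+,a^-]=\Theta(a,b)^-K_{-|b|}-\Theta(b,a)^+K_{|a|}.
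\]
\item A homogeneous element of $\Hv L^+$ of positive rank that commutes with $\Hv^-$ is zero.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Killing the sheaves of positive rank is a bialgebra projection $\mathrm{pr}$ from $H\,\C[\K]$ to $\Ht\C[\K]$. The space $\Hv$ consists of the $b$ with $(\mathrm{id}\otimes\mathrm{pr})\Delta(b)=b\otimes1$, so it is stable under $\Ht\C[\K]\,\tr$. Modulo the left ideal generated by the non-zero torsion sheaves, $[T]\tr b\equiv[T]b$. This gives \eqref{eq:hecke}. Subobjects of bundles are bundles, so \eqref{eq:cross} reduces to \eqref{eq:dual}. That formula implies $\mathsf S^{-1}(a^-)\tr b=a^*b$, which completes the proof of stability.

(ii) Suppose that two consecutive Harder--Narasimhan slopes of the bundle on $X$ underlying $E$ differ by more than $2g-2+\sum_{p_x>1}d_x$. The corresponding subbundle $E'\subset E$ satisfies $\Ext^1(E/E',E')=0$, so $[E]\in\mathfrak m^2$. In each class this applies to all but finitely many bundles. Hence $\mathfrak m=V\oplus\mathfrak m^2$, and $V$ generates by induction on the rank. The subspace $\mathfrak m^2$ is stable under $L$, thus under the Hecke operators and their adjoints. So is $V$.

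(iii) Let $b\in V$ have rank $n$, and let $E$ be a bundle with $0<\rk E<n$. For a sheaf $M$ of rank $n-\rk E$, the bundle part of $[M][E]$ lies in $\mathfrak m^2$; to see this, factor $[M]$ as a bundle times a torsion sheaf. So $\sum b'\otimes b''$ is $b\otimes1$ plus terms with $b'$ torsion and $b''$ of rank $n$. Substitute this, and the same description of $a$, in \eqref{eq:cross}.

(iv) Let $L'$ be generated by $\Ht^\pm$ and the $K_\beta$ with $\rk\beta=0$. By \eqref{eq:smash}, $D$ is the direct sum of the $L'$-bimodules $D_m=\Hv^+L'K_{m|\cO|}\Hv^-$. We claim that $a^-b^+\in\sum_{m\leq\rk a}D_m$ for homogeneous $a\in H$ and $b\in\Hv$. Use induction on $\rk a$. Moving the torsion factor of $a$ through $b$, we may assume that $a\in\Hv$. The right side of \eqref{eq:cross} lies in the required sum. The terms of the left side other than $a^-b^+$ have $\rk a''>0$, so by induction they lie in $\sum_{m<\rk a}D_m$. This proves the claim. It also shows that, for $a,b\in\Hv$ of the same rank $n$, the component of $a^-b^+$ in $D_n$ is $\Theta(b,a)^+K_{|a|}$.

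Write the given element as $u=\sum b_sl_s$, with $l_s\in L^+$ and the $b_s\in\Hv$ homogeneous, orthonormal, of rank $n>0$. Suppose that the sum is non-empty and all $l_s$ are non-zero. Choose $t$ such that no $|b_s|-|b_t|$ is the class of a non-zero torsion sheaf. Then $\Theta(b_s,b_t)=\delta_{st}$, so the component of $b_t^-u$ in $D_n$ is $K_{|b_t|}l_t\neq0$. But $ub_t^-\in D_0$, a contradiction.
\end{proof}

\section{Cusp forms}\label{se:cusp}

\subsection{Local Hecke modules}
Fix $x$, with uniformizer $\varpi$, and let $G_n$ be the group $GL_n$ over the local field at $x$. A bundle of rank $n$ on the formal neighbourhood of $x$, trivialized away from $x$, is a $p_x$-periodic chain of lattices. Let $\mathcal C_n$ be the set of these chains. Its $G_n$-orbits are the types, and the stabilizers are parahoric subgroups.

For an admissible representation $\pi$ of $G_n$, let $W(\pi)$ be the space of equivariant maps $\mathcal C_n\to\pi$. It is graded by the types and is a $B_x$-module through \eqref{eq:hecke}. The functor $W$ is exact. It is the functor of affine Schur--Weyl duality (compare \cite{DDF}); we prove what we need in our normalization. The sign $\times$ denotes normalized parabolic induction.

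\begin{lemma}\label{le:schur}
If $\pi$ is irreducible, $W(\pi)$ is zero or simple. For all $\pi_1$ and $\pi_2$, one has $W(\pi_1\times\pi_2)\simeq W(\pi_1)\otimes W(\pi_2)$.
\end{lemma}
\begin{proof}
The stabilizers being compact and open, $W(\pi)$ is zero or simple over the algebra spanned by the $G_n$-orbits of pairs $(E,E')$ of chains. Replacing $E'$ by $\varpi^NE'$ only rescales the corresponding operator, so we may assume that $E'\subset E$. By the uniqueness of projective covers, the orbit is then determined by the type of $E$ and the isomorphism class of $E/E'$. Since the $K_\beta$ separate the types, $B_x$ yields all these operators.

Let $P$ be the stabilizer of a subspace of dimension $n_2$. A chain $E$ determines a chain $E_2$ in this subspace and a chain $E_1$ in the quotient. The unipotent radical of $P$ is transitive on the chains with given $E_1$ and $E_2$. Extend $E_1$ and $E_2$ trivially to bundles on $\X$. Then $v^{\langle E_1,E_2\rangle}$ transforms under $P$ by the square root of the modular character. Frobenius reciprocity therefore identifies $\phi_1\otimes\phi_2$ with the map $E\mapsto v^{\langle E_1,E_2\rangle}\phi_1(E_1)\otimes\phi_2(E_2)$.

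Fix subchains $E_i'\subset E_i$, with quotients $T_i$. The subchains $E'\subset E$ inducing them are parametrized by $\Hom(E_1',T_2)$. This space surjects onto $\Ext^1(T_1,T_2)$, and the image of $E'$ is the extension $E/E'$. By Riedtmann's formula, the number of $E'$ with $E/E'\simeq T$ is
\[
q^{\langle E_1,T_2\rangle}\,\phi^T_{T_1T_2}\,|\Aut T_1|\,|\Aut T_2|/|\Aut T|.
\]
Moreover,
\begin{multline*}
\langle T,E'\rangle+\langle E_1',E_2'\rangle+2\langle E_1,T_2\rangle\\
=\langle E_1,E_2\rangle+\langle T_1,E_1'\rangle+\langle T_2,E_2'\rangle+\langle T_1,T_2\rangle+|T_2|\cdot|E_1'|.
\end{multline*}
Hence $[T]$ acts through $\Delta([T])$.
\end{proof}

Let $\chi_\gamma$ be the unramified character with $\chi_\gamma(\varpi)=\gamma$. Let $\St_k(\gamma)$ be the Steinberg representation of $G_k$ twisted by $\chi_\gamma\circ\det$. It is a subquotient of $\chi_{t_1}\times\dots\times\chi_{t_k}$, where $t_s=\gamma v_x^{2s-k-1}$. It has a line of Iwahori-fixed vectors, and no vector fixed by a larger parahoric subgroup.

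\begin{proposition}\label{pr:local}
There are bases $(\mu_{s,m})_{1\leq s\leq p_x}$ of the spaces $\h_{x,m}$, and numbers $\tau_j$ of modulus $v_x^{-j}$, such that
\begin{equation}\label{eq:mu}
(\mu_{s,m},\mu_{s',m})=\delta_{ss'}\,q_x^{-m(s-1)}\,\frac{1-q_x^{-m}}m,\qquad\mu_{j+1,m}-\mu_{j,m}=\bar\tau_j^{\,m}\lambda_{(x,j),md_x}.
\end{equation}
Let $\pi=\St_{k_1}(\gamma_1)\times\dots\times\St_{k_l}(\gamma_l)$, with $W(\pi)\neq0$. Then all $k_a$ are at most $p_x$, and $W(\pi)$ has a lowest weight, of type $n_{x,s}=\#\{a\mid k_a\geq s\}$. The corresponding weight space is a line. On it, $h\in\h_{x,m}$ acts by $(h,\lambda)$, where
\begin{equation}\label{eq:lam}
\lambda=\sum_a\bar\gamma_a^{\,m}\sum_{s=1}^{k_a}v_x^{m(2s-k_a-1)}\mu_{s,m}.
\end{equation}
\end{proposition}
\begin{proof}
In this proof we write $q,v$ for $q_x,v_x$, and divide all degrees by $d_x$. The module $W(\chi_\gamma)$ has a basis $w_1,\dots,w_{p_x}$ indexed by the types. Define $\mu_{s,m}$ by requiring that $h\in\h_{x,m}$ act on $w_s$ by $\gamma^m(h,\mu_{s,m})$. This does not depend on $\gamma$; take $\gamma=1$.

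The sheaf $T_m=\cO/\cO(-mx)$ acts on $w_1$ by $v^{-m}$, and no other torsion sheaf contributes to the coefficient of $w_1$. Lemma~\ref{le:riesz} gives
\begin{equation}\label{eq:Q}
\exp\sum_{m\geq1}\mu_{1,m}u^m=\sum_{m\geq0}v^{-m}|\Aut T_m|\,[T_m]\,u^m.
\end{equation}
As $|\Aut T_m|=q^m-q^{m-1}$ for $m\geq1$, this series acts on $w_1$ by $(1-u/q)/(1-u)$. It acts on $w_s$ by $1$ for $s>1$, since $T_m$ is not a quotient of a line bundle of that type. This proves the first formula in \eqref{eq:mu} for $s=1$.

The action on $W(\chi_1)$ extends to the double of $H_x$, with $C=1$. Indeed, we may view it as the action $\tr$ on those functions on line bundles that depend only on the type at $x$ and are supported on the type of $\cO$ elsewhere. The operator $e_{j,k}$ maps $w_j$ into $\C w_{j+1}$ and kills the other basis vectors, and $e_{j,0}w_j\neq0$. By \eqref{eq:he}, $e_{j,k}$ acts as $\tau_j^ke_{j,0}$ for some $\tau_j\neq0$, and the second formula in \eqref{eq:mu} holds.

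By \eqref{eq:ef} with $l=0$, the series $\exp\sum\lambda_{j,m}u^m$ acts by
\[
\frac{1-q\tau_ju}{1-\tau_ju}\ \text{ on }w_j,\qquad\frac{1-\tau_ju/q}{1-\tau_ju}\ \text{ on }w_{j+1},
\]
and by $1$ on the other $w_s$. Thus $m(\mu_{j+1,m}-\mu_{j,m},\mu_{s,m})$ equals $|\tau_j|^{2m}(1-q^m)$ if $s=j$, equals $|\tau_j|^{2m}(1-q^{-m})$ if $s=j+1$, and vanishes otherwise. Induction on $j$ now gives the orthogonality, the norms, and $|\tau_j|=v^{-j}$.

The types occurring in $W(\St_k(\gamma))$ are those with entries $0$ and $1$, each with multiplicity one. So this module is non-zero only if $k\leq p_x$, and its lowest vector $w$ has type $(1^k,0,\dots,0)$. It is a subquotient of $\bigotimes W(\chi_{t_s})$, on which $\h$ acts triangularly by Proposition~\ref{pr:tube}(i). Hence $h\in\h_{x,m}$ acts on $w$ by $\sum_{s\leq k}t_{\sigma(s)}^m(h,\mu_{s,m})$, for some permutation $\sigma$.

For $j<k$, both $e_{j,0}$ and $f_{j,-1}$ kill $w$, since they would produce a type with an entry $2$. By \eqref{eq:ef}, $\lambda_{j,1}$ kills $w$. By \eqref{eq:mu} this means that $t_{\sigma(j+1)}=qt_{\sigma(j)}$, so $\sigma$ is the identity. This proves \eqref{eq:lam} for one block. The general case follows from Lemma~\ref{le:schur} and Proposition~\ref{pr:tube}(i).
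\end{proof}

\subsection{The currents attached to cusp forms}
Let $\mathbf A$ be the ring of ad\`eles of $X$. Consider the cuspidal automorphic representations $\pi=\bigotimes\pi_x$ of $GL_n(\mathbf A)$, $n\geq1$, such that $W(\pi)=\bigotimes_xW(\pi_x)$ is non-zero. They are permuted by the twists $\pi\mapsto\pi\otimes z^{\deg\det}$, $z\in\C^\times$. Fix a closed point $x_0$. Let $\Pi$ be a set of representatives of the twist classes, with central characters trivial on a uniformizer at $x_0$. The twists fixing $\pi$ form the group of $d_\pi$-th roots of unity, for some $d_\pi\geq1$.

Cuspidal representations occur with multiplicity one \cite{Sha}, and all $\pi_x$ are tempered \cite[Th\'eor\`eme VI.10]{Laf}. Having Iwahori-fixed vectors, $\pi_x$ is therefore a product of representations $\St_{k_a}(\gamma_a)$ with $|\gamma_a|=1$ \cite{Zel}. Define $\lambda_{\pi,r}\in\h_r$ as the sum of the elements \eqref{eq:lam} over all $(x,m)$ with $md_x=r$. Put $I=\Pi\sqcup J$, and $d_j=d_x$ for $j\in J$ over $x$.

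\begin{proposition}\label{pr:cusp}
For each $\pi\in\Pi$ there is a current $(e_{\pi,k})$ in $V$, with data $(d_\pi,\alpha_\pi,\lambda_\pi)$, where $\alpha_\pi$ has the rank of $\pi$ and the lowest types of the $W(\pi_x)$. One has $[e_{i,k},f_{j,l}]=0$ for all distinct $i,j\in I$. The space $V$ is spanned by the $\Ht\tr e_{\pi,k}$, and also by the $L^+\tr e_{\pi,k}$.
\end{proposition}
\begin{proof}
In the ad\`elic description of bundles, $W(\pi)$ is a space of cuspidal functions, with finite support in each degree. Tensoring with $\cO(x_0)$ shifts degrees in rank $n$ by $N=nd_{x_0}$. The cuspidal functions invariant under this shift form the orthogonal sum of the $W(\pi\otimes z^{\deg\det})$, where $\pi\in\Pi$ has rank $n$ and $z$ runs over the $N$-th roots of unity modulo the $d_\pi$-th roots. The scalar product is Green's form summed over one period; on each type it is a multiple of the $L^2$ product. Twisting multiplies a function by $z^{\deg}$. Hence $V$ is the orthogonal sum of the spaces $V_\pi$ spanned by the homogeneous components of the elements of $W(\pi)$. Each $V_\pi$ is stable under the Hecke operators, and therefore under their adjoints.

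Let $\phi_\pi$ span the lowest weight space of $W(\pi)$. It is an eigenvector for the twists fixing $\pi$, so it is supported in one class of degrees modulo $d_\pi$. It is orthogonal to its twists by the other $N$-th roots of unity. By Fourier inversion, its components in that class all have the same norm. Normalizing, we write $\phi_\pi=\sum_{k\in d_\pi\Z}e_{\pi,k}$, with orthonormal $e_{\pi,k}$ of class $\alpha_\pi+k\delta$. They form a basis of the lowest weight space of $V_\pi$.

Proposition~\ref{pr:local} gives $h\tr e_{\pi,k}=(h,\lambda_{\pi,r})e_{\pi,k+r}$ for $h\in\h_r$. In particular $\lambda_{\pi,r}=0$ unless $d_\pi\mid r$, and $h^*e_{\pi,k}=(\lambda_{\pi,r},h)e_{\pi,k-r}$. Operators that lower the weight kill $e_{\pi,k}$. So \eqref{eq:smash}, \eqref{eq:dual} and Proposition~\ref{pr:tube}(i) yield \eqref{eq:he}. Lemma~\ref{le:riesz} gives $\Theta(e_{\pi,k},e_{\pi,l})=\theta_{\pi,k-l}$, while $\Theta(e_{\pi,k},e_{\pi',l})=0$ for $\pi\neq\pi'$. Lemma~\ref{le:vec}(iii) then gives \eqref{eq:ef} and $[e_{\pi,k},f_{\pi',l}]=0$.

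For $j\in J$, formula \eqref{eq:dual} shows that $f_{j,0}$ commutes with every $e_{\pi,k}$. Taking repeated commutators with $\h^\pm$, we obtain the same for all $f_{j,l}$. Applying $\omega$ gives $[e_{j,l},f_{\pi,k}]=0$.

By Lemma~\ref{le:schur}, $V_\pi=\sum_k\Ht\tr e_{\pi,k}$. By Proposition~\ref{pr:tube}(iii), we may replace $\Ht$ by $L^+$.
\end{proof}

\subsection{Structure functions}
For $i,j\in I$, put
\[
c_{ij}(t)=v^{\alpha_i\cdot\alpha_j}\exp\sum_{r\geq1}(\lambda_{i,r},\lambda_{j,r})\,t^r.
\]

\begin{proposition}\label{pr:c}
There are finite multisets $\Gamma_{ij}$ of complex numbers of modulus $1$ such that
\begin{equation}\label{eq:c}
c_{ij}(t)=\Bigl(\frac{q^{d_i}-t^{d_i}}{1-q^{d_i}t^{d_i}}\Bigr)^{\delta_{ij}}\prod_{\gamma\in\Gamma_{ij}}\frac{1-v\gamma t}{v-\gamma t}.
\end{equation}
They satisfy the following condition.
\begin{description}
\item[(S)] $\Gamma_{ji}=\overline{\Gamma_{ij}}$; the multiset $\Gamma_{ij}$ is stable under multiplication by $d_i$-th roots of unity; and $1$ has even multiplicity in $\Gamma_{ii}$.
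\end{description}
For $\pi,\pi'\in\Pi$, the elements of $\Gamma_{\pi\pi'}$ are the $\gamma$ for which $t=(v\gamma)^{-1}$ is a zero of the Rankin--Selberg function $L(\tilde\pi\times\pi',t)$, where $t=q^{-s}$, counted with multiplicity.
\end{proposition}
\begin{proof}
For $i,j\in J$, use Proposition~\ref{pr:tube}(ii). The multiset $\Gamma_{ij}$ consists of the $d_x$-th roots of unity if $i$ and $j$ are adjacent over $x$, and is empty otherwise.

Let $i=(x,j)$ and $\pi\in\Pi$. Formulae \eqref{eq:mu} and \eqref{eq:lam} give
\[
(\lambda_{i,md_x},\lambda_{\pi,md_x})=-\frac{v_x^m-v_x^{-m}}m\sum_{a:\,k_a=j}(v_x^j\tau_j\gamma_a)^m,
\]
and \eqref{eq:euler} gives $\alpha_i\cdot\alpha_\pi=-d_x\#\{a\mid k_a=j\}$. So we take for $\Gamma_{i\pi}$ all the $d_x$-th roots of the numbers $v_x^j\tau_j\gamma_a$ with $k_a=j$, and for $\Gamma_{\pi i}$ their conjugates.

Now let $\pi,\pi'\in\Pi$. A pair of blocks $\St_k(\gamma)$ of $\pi_x$ and $\St_l(\gamma')$ of $\pi'_x$ contributes
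\[
\frac{1-q_x^{-m}}m\sum_{s=1}^{\min(k,l)}\bigl(\bar\gamma\gamma'v_x^{2s-k-l}\bigr)^m
\]
to $(\lambda_{\pi,md_x},\lambda_{\pi',md_x})$. By \cite{JPSS}, the local factor of $L(t)=L(\tilde\pi\times\pi',t)$ is the product, over the same pairs of blocks and the same $s$, of $(1-\bar\gamma\gamma'v_x^{2s-k-l}t^{d_x})^{-1}$. Hence
\begin{equation}\label{eq:LL}
c_{\pi\pi'}(t)=v^{\alpha_\pi\cdot\alpha_{\pi'}}L(t)/L(t/q).
\end{equation}

Lafforgue \cite[VI.9, VII.5, VII.6]{Laf} attaches to $\pi$ an irreducible lisse $\ell$-adic sheaf $\sigma_\pi$ away from the weighted points. It is pure of weight $0$, and the construction is compatible with twists and with the local correspondence. In particular, its monodromy at $x$ is unipotent with Jordan blocks of sizes $k_a$, and $L(t)$ is the $L$-function of the direct image $\mathcal M$ on $X$ of $\mathcal Hom(\sigma_\pi,\sigma_{\pi'})$. The geometric cohomology $H^1(\mathcal M)$ is pure of weight $1$ \cite[3.2.3]{Del}. The group $H^0(\mathcal M)$ vanishes if $\pi\neq\pi'$. If $\pi=\pi'$, its Frobenius eigenvalues are the $d_\pi$-th roots of unity. With Poincar\'e duality for $H^2$, and $d=d_\pi$, we get
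\[
L(t)=\bigl((1-t^d)(1-q^dt^d)\bigr)^{-\delta_{\pi\pi'}}\prod_{\gamma\in\Gamma_{\pi\pi'}}(1-v\gamma t),\qquad|\gamma|=1.
\]
The stalk of $\mathcal M$ at $x$ has dimension $\sum_{a,b}\min(k_a,k'_b)=\sum_sn_{x,s}n'_{x,s}$. The Grothendieck--Ogg--Shafarevich formula and \eqref{eq:euler} thus give
\[
\alpha_\pi\cdot\alpha_{\pi'}=\chi(\mathcal M)=2d\,\delta_{\pi\pi'}-\#\Gamma_{\pi\pi'}.
\]
Substituting in \eqref{eq:LL} proves \eqref{eq:c}.

The first part of (S) follows from the Hermitian symmetry of Green's form. The second follows from the vanishing of $\lambda_{i,r}$ for $d_i\nmid r$. For the third, note that $\mathcal End(\sigma_\pi)$ is orthogonally self-dual. So Frobenius divided by $v$ preserves a symplectic form on $H^1(\mathcal M)$, and its eigenvalue $1$ has even multiplicity.
\end{proof}

\section{Quadratic and cubic relations}\label{se:rel}

In this section $I$ is any set, equipped with integers $d_i\geq1$ and finite multisets $\Gamma_{ij}$ in the unit circle satisfying (S). The $c_{ij}$ are defined by \eqref{eq:c}.

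\subsection{The ideal of relations}
Let $\Sigma_i$ be the quotient of $\C^\times$ by the $d_i$-th roots of unity, and let $\Sigma=\bigsqcup\Sigma_i$. For $y\in\Sigma_i$ and $z\in\Sigma_j$, put
\[
c(y,z)=c_{ij}(z/y)=\frac{N(y,z)}{N^*(y,z)},
\]
with
\[
N=(q^{d_i}y^{d_i}-z^{d_i})^{\delta_{ij}}\prod_{\gamma\in\Gamma_{ij}}(y-v\gamma z),\qquad N^*=(y^{d_i}-q^{d_i}z^{d_i})^{\delta_{ij}}\prod_{\gamma\in\Gamma_{ij}}(vy-\gamma z).
\]
These two polynomials are coprime. Condition (S) gives $c(y,z)c(z,y)=1$ and $c(y,y)=-1$.

Let $\E=\bigoplus\E_n$ be the free algebra on symbols $e_{i,k}$, $k\in d_i\Z$. Identify $e_{i_1,k_1}\cdots e_{i_n,k_n}$ with the function $z_1^{k_1}\cdots z_n^{k_n}$ on $\Sigma_{i_1}\times\dots\times\Sigma_{i_n}$. Then $\E_n$ is the space of regular functions on $\Sigma^n$ supported on finitely many components. The formula
\[
(s_aF)(\dots,z_a,z_{a+1},\dots)=c(z_{a+1},z_a)\,F(\dots,z_{a+1},z_a,\dots)
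\]
defines an action of $\mathfrak S_n$ on rational functions. Let $\Sym$ be the sum of the $n!$ operators, and $\R_n$ its kernel in $\E_n$. Then $\R=\bigoplus\R_n$ is an ideal, and $\E/\R$ is the shuffle algebra generated in degree one.

The coefficients of the \emph{quadratic series}
\begin{equation}\label{eq:quad}
N^*(y,z)\,e_i(y)e_j(z)-N(y,z)\,e_j(z)e_i(y)
\end{equation}
span the elements $F-s_1F$ with $F$ divisible by $N^*$. So they lie in $\R$.

When $\Gamma_{ij}\neq\emptyset$, let $y,z$ be variables on $\Sigma_i$ and $w$ a variable on $\Sigma_j$. Put $P_1=\prod(y/v-\gamma w)$ and $P_2=\prod(vz-\gamma w)$, the products being over $\Gamma_{ij}$. The \emph{cubic series} is
\begin{equation}\label{eq:cub}
M\Bigl(\frac{P_1}{c(y,w)}\,e_i(y)e_i(z)e_j(w)-\frac{P_2}{c(w,z)}\,e_j(w)e_i(y)e_i(z)+\frac{P_2-P_1}{c(z,y)}\,e_i(z)e_j(w)e_i(y)\Bigr),
\end{equation}
where $M$ is the least common denominator of the three fractions. Use the action of $\mathfrak S_3$ to bring all terms to the order $y,z,w$. The sum becomes $M\,c(w,y)\,(P_1-P_2+P_2-P_1)=0$. So the coefficients of \eqref{eq:cub} lie in $\R$.

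Call \emph{triangle} a point $(y,y/q,w)$ of $\Sigma^3$ with $|w|=|y|/v$ and $c(y,w)=0$. Near a triangle, $P_1$ and $P_2$ cancel exactly the zeros of $c(y,w)$ and $c(w,z)$. The difference $P_2-P_1$ cancels the simple zero of $c(z,y)$. So $M$ and the first fraction are invertible there. The three coordinates of a triangle are distinct. We can therefore multiply \eqref{eq:cub} by a function equal to $1$ at the triangle and to $0$ at its other permutations, and take the constant term. Thus some linear combination of coefficients of \eqref{eq:cub} does not vanish at the triangle.

\begin{theorem}\label{th:rel}
Let $\J_3\subset\R_3$ be a subspace stable under multiplication by symmetric regular functions, whose elements do not all vanish at any triangle. Then $\J_3$ and the coefficients of \eqref{eq:quad} generate the ideal $\R$. In particular, the coefficients of \eqref{eq:quad} and \eqref{eq:cub} generate $\R$.
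\end{theorem}

When all $d_i$ equal $1$, presentations of this kind are due to Negu\c t, Sala and Schiffmann \cite{NSS}, building on \cite{Neg1}; for simply laced Cartan matrices see also \cite{Neg2}. We borrow from these papers the use of lexicographically ordered words, and from Feigin and Odesskii the specialization along geometric progressions. Our argument is local on $\Sigma$, which makes it insensitive to the $d_i$.

\subsection{Proof of Theorem~\ref{th:rel}}
Let $\J\subset\R$ be the ideal generated by the given elements.

\medskip\noindent\emph{Step 1: localization.}
The spaces $\J_n$ and $\R_n$ are coherent modules on $\Sigma^n/\mathfrak S_n$. It suffices to compare their completions at each point, that is, at each multiset of $n$ points of $\Sigma$. The completion of $\E_n$ is a sum of copies of $\C[[t_1,\dots,t_n]]$, one for each ordering $\xi_1\cdots\xi_n$ of the multiset, with $z_a=\xi_ae^{t_a}$. We call these orderings \emph{words}, and speak of a series \emph{on} a word.

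For $\xi\neq\eta$, let $m(\xi,\eta)\geq0$ be the order of the zero of $c$ at $(\xi,\eta)$, taken to be $0$ if $c$ has no zero there. Put $m(\xi,\xi)=-1$. We have $m(\xi,q\xi)=1$. In every other case where $m(\xi,\eta)>0$, we have $|\eta|=|\xi|/v$ and $m(\eta,\xi/q)=m(\xi,\eta)$. Conversely, this equality holds whenever $|\eta|=|\xi|/v$.

Near $(\xi,\eta)$ we can write
\[
c=\frac{(t-t')^{m(\xi,\eta)}\,u_{\xi\eta}(t,t')}{(t'-t)^{m(\eta,\xi)}\,u_{\eta\xi}(t',t)}
\]
with invertible series $u_{\xi\eta}$. For $\xi=\eta$, take $u_{\xi\xi}=\sqrt{-c}$. Multiplying the series on each word by $\prod_{a<b}u_{\xi_a\xi_b}(t_a,t_b)$, we may assume that all $u_{\xi\eta}$ equal $1$. The completion of $\R_n$ is then the kernel of
\[
\Phi(F)=\sum F\prod_{a<b}(t_a-t_b)^{m(\xi_a,\xi_b)}.
\]
Here a group of variables is fixed for each point $\xi$, one variable per occurrence, and the sum runs over all ways of assigning them to the positions carrying $\xi$. The values of $\Phi$ lie in the ring $\Lambda$ of power series symmetric in each group, and $\Phi$ is $\Lambda$-linear.

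Choose a total order on $\Sigma$ such that $|\xi|<|\eta|$ implies $\xi<\eta$, and order the words lexicographically. Congruences are modulo the completion of $\J_n$. A series on a word is \emph{reducible} if it is congruent to a sum of series on smaller words.

\medskip\noindent\emph{Step 2: rewriting rules.}
The quadratic relations give (a) and (b) below.
\begin{description}
\item[(a)] Let $\xi_a\neq\xi_{a+1}$. A series divisible by $(t_a-t_{a+1})^{m(\xi_{a+1},\xi_a)}$ is congruent to a series on the word with these two letters exchanged. The new series is divisible by $(t_a-t_{a+1})^{m(\xi_a,\xi_{a+1})}$.
\item[(b)] If $\xi_a=\xi_{a+1}$, a series symmetric in $t_a$ and $t_{a+1}$ is congruent to $0$.
\item[(c)] Let $\xi/q\leq\eta<\xi$. Modulo $\J$, a factor $\xi\,(\xi/q)\,\eta$ of a word can be replaced by permutations of it that begin with $\xi/q$ or $\eta$.
\item[(d)] On words whose letters lie in one progression $\xi q^{\Z}$, elements with the same image under $\Phi$ are congruent. The same holds for such a factor of a longer word, the other variables being parameters.
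\end{description}
Let us prove (c). If $\eta=\xi/q$, write $F(t_1,t_2,t_3)$ as $F(t_1,t_1,t_2+t_3-t_1)$ plus a multiple of $t_1-t_2$, and apply (b) and (a). If $\eta\neq\xi/q$ and $m(\xi,\eta)=0$, then $m(\eta,\xi/q)=m(\eta,\xi)=0$, and (a) moves $\eta$ to the front.

In the remaining case $(\xi,\xi/q,\eta)$ is a triangle. Some element of $\J_3$ has an invertible component on this word. By (a), its component on $\xi\,\eta\,(\xi/q)$ is congruent to a non-invertible series on $\xi\,(\xi/q)\,\eta$, because $m(\eta,\xi/q)>0$. We obtain a relation with an invertible component on $\xi\,(\xi/q)\,\eta$ and no other component beginning with $\xi$. Since the three letters are distinct, the completed ring of symmetric functions is the full ring of power series. We may thus multiply this relation by any series, which proves (c).

For (d), rule (a) moves every series to the word whose letters are in decreasing order. Rule (b) then replaces it by a series antisymmetric in each group of variables. On such series $\Phi$ is a non-zero multiple of division by Vandermonde determinants, so it is injective.

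\medskip\noindent\emph{Step 3: standard words.}
A \emph{run} is a word $\xi,\xi/q,\dots,\xi/q^k$. Decompose a word $\w$ into maximal runs $\rho_1\cdots\rho_l$. Call $\w$ \emph{standard} if the first letters of the runs weakly increase, and runs with the same first letter have weakly decreasing lengths. For standard $\w$, let $\spe$ be the specialization that sets all variables of $\rho_b$ equal to a new variable $y_b$. Let $\Alt$ be antisymmetrization in the $y_b$ under the permutations of equal runs. We claim that, for a series $F$ on $\w'$,
\begin{equation}\label{eq:sp}
\spe\Phi(F)=\begin{cases}0&\text{if }\w'<\w,\\ \Omega\cdot\Alt(\spe F)&\text{if }\w'=\w,\end{cases}
\end{equation}
where $\Omega$ is a non-zero product of powers of the $y_b-y_{b'}$.

The denominators in $\Phi$ involve equal letters, hence different runs, so we can specialize term by term. Since $m(\xi/q,\xi)=1$, a term vanishes unless the variables of every run occur in their own order. The surviving terms thus exhibit $\w'$ as a shuffle of $\rho_1,\dots,\rho_l$.

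A shuffle that is at most $\w$ must begin with a run having the same first letter $\xi$ as $\rho_1$. While $\rho_1$ lasts, the following letters of $\w$ are less than $\xi$, whereas every other run begins with a letter at least $\xi$. So the shuffle must continue with the same run, and that run must equal $\rho_1$. By induction, $\w'=\w$, and the surviving terms come from the permutations of equal runs. Two equal runs of length $k+1$ contribute the exponent $k-(k+1)=-1$ to $\Omega$, and equal runs are adjacent. So $\Omega$ is antisymmetric under these permutations, and \eqref{eq:sp} follows.

\medskip\noindent\emph{Step 4: every series on a non-standard word is reducible.}
Such a word has two consecutive maximal runs in the wrong order. Let the first be $\rho=\xi_0\cdots\xi_k$, and let the second begin with $\eta$. By maximality, $\eta\neq\xi_k/q$.

Suppose that $\eta<\xi_0$. If $\eta<\xi_k$, then $m(\eta,\xi_k)=0$ and (a) applies. Otherwise $\xi_{i+1}\leq\eta<\xi_i$ for some $i<k$. Then $m(\eta,\xi_j)=0$ for $j\geq i+2$, so (a) moves $\eta$ next to $\xi_{i+1}$. Rule (c) then replaces $\xi_i$ by a smaller letter.

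Suppose that $\eta=\xi_0$ and the second run is longer. The word then has a factor $\rho\rho'$, where $\rho'=\xi_0\cdots\xi_{k+1}$. The image under $\Phi$ of the series $1$ on $\rho'\rho$ is homogeneous of degree $(k+1)-(k+1)=0$. It is non-zero by \eqref{eq:sp}. So the series on $\rho'\rho$ map onto $\Lambda$. By (d), we may replace $\rho\rho'$ by the smaller factor $\rho'\rho$.

\medskip\noindent\emph{Step 5: a series $F$ on a standard word is reducible if $\Alt(\spe F)=0$.}
The kernel of $\spe$ is generated by the differences $t_a-t_{a+1}$ inside runs. Their multiples are reducible by (a). The kernel of $\Alt$ is the sum of the spaces of series symmetric in $y_b,y_{b+1}$, for $\rho_b=\rho_{b+1}$. Lift such a series by replacing each $y$ by the first variable of its run. On the factor $\rho_b\rho_{b+1}$, the lift is an element of the ring $\Lambda$ of that factor. Now $\Phi(1)=0$ on $\rho_b\rho_{b+1}$, since it is a power series homogeneous of degree $-1$. By (d), the lift is congruent to $0$.

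\medskip\noindent\emph{Conclusion.}
Let $\Phi(F)=0$ and suppose that $F\not\equiv0$. Choose a representative of $F$ whose largest word $\w$ is as small as possible. By Step 4, $\w$ is standard. By \eqref{eq:sp} and Step 5, the component on $\w$ is reducible. This contradicts the choice of the representative.\qed

\section{Link with quantum loop algebras}\label{se:link}

\subsection{The main theorem}
We return to $I=\Pi\sqcup J$, with the data $(d_i,\alpha_i,\lambda_i)$ and $\Gamma_{ij}$ of Section~\ref{se:cusp}. The Hermitian spaces $\h_r$ and the vectors $\lambda_{i,r}$ are given explicitly by \eqref{eq:mu} and \eqref{eq:lam}.

Let $U(\X)$ be the algebra generated by the $K_\beta$ for $\beta\in\K$, by elements $h^+$ and $h^-$ depending linearly and antilinearly on $h\in\h$, and by $e_{i,k}$, $f_{i,k}$ for $i\in I$ and $k\in d_i\Z$. We put $C=K_\delta$ and impose the following relations, together with their images under the antilinear substitution $e\leftrightarrow f$, $h^+\leftrightarrow h^-$, $K_\beta\mapsto K_{-\beta}$.
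\begin{description}
\item[(U1)] $K_0=1$, $K_\beta K_{\beta'}=K_{\beta+\beta'}$, $[K_\beta,h^+]=0$, and $K_\beta e_{i,k}=v^{\beta\cdot\alpha_i}e_{i,k}K_\beta$.
\item[(U2)] The $h^+$ commute with each other, and \eqref{eq:heis} holds.
\item[(U3)] Relations \eqref{eq:he} and \eqref{eq:ef} hold for each $i$, and $[e_{i,k},f_{j,l}]=0$ for $i\neq j$.
\item[(U4)] The quadratic series \eqref{eq:quad} and the cubic series \eqref{eq:cub} vanish.
\end{description}

\begin{theorem}\label{th:main}
For every weighted curve $\X$ over $\mathbf F_q$, sending each generator to the element of the same name defines an isomorphism from $U(\X)$ onto the reduced Drinfeld double $D$ of the Hall algebra of $\X$.
\end{theorem}

By Lemma~\ref{le:vec}(ii) and Proposition~\ref{pr:cusp}, the Hall algebra itself corresponds to the subalgebra generated by the $e_{\pi,k}$, the $h^+$, and the positive Chevalley generators of the algebras $U_{v_x}(\widehat{\mathfrak{sl}}_{p_x})$.

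\subsection{Structure of the double}
Relations (U1)--(U3) hold in $D$ by Propositions~\ref{pr:tube} and~\ref{pr:cusp}. Let $D^+$ be the $R$-subalgebra generated by all the $e_{i,k}$, and let $D^-=\omega(D^+)$.

\begin{lemma}\label{le:tri}
One has $D^+=\Hv L^+$ and $D=D^+\otimes_RL^0\otimes_RD^-$.
\end{lemma}
\begin{proof}
By Proposition~\ref{pr:tube}(iv), $\Delta(L^+)\subset L\otimes L^+$. So \eqref{eq:smash} shows that $\Hv\otimes L^+=L^+\otimes\Hv$ is a subalgebra. It contains $D^+$. For $j\in J$ and homogeneous $b\in V_\pi$, the same formulae show that $e_{j,k}\tr b-e_{j,k}b$ is a sum of products $b_1l$. Here $l\in L^+_>$, and $b_1\in V_\pi$ has lower weight than $e_{j,k}\tr b$. Induction on the weight and Proposition~\ref{pr:cusp} give $V_\pi\subset D^+$. Hence $\Hv\subset D^+$. The second assertion now follows from $D=\Hv^+\otimes L\otimes\Hv^-$ and Proposition~\ref{pr:tube}(iii).
\end{proof}

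\begin{proposition}\label{pr:ker}
The kernel of the natural map $R\otimes\E\to D^+$ is $R\otimes\R$.
\end{proposition}
\begin{proof}
Put
\[
\psi_j^+(z)=K_{\alpha_j}\sum_r\theta^+_{j,r}z^{-r},\qquad\psi_j^-(z)=K_{-\alpha_j}\sum_r\theta^-_{j,r}(Cz)^r.
\]
Relations (U1) and (U3) give
\[
[e_i(z),f_{j,l}]=\delta_{ij}\,z^{-l}\bigl(C^{-l}\psi_j^-(z)-C^l\psi_j^+(z)\bigr),\qquad\psi_j^\pm(y)\,e_i(z)=c(y,z)\,e_i(z)\,\psi^\pm_j(y).
\]
In the last formula $c(y,z)$ is expanded at $y=\infty$ for $\psi^+$, and at $y=0$ for $\psi^-$. For $\psi^-$ we have used $c_{ij}(y/z)^{-1}=c_{ji}(z/y)$, which follows from Proposition~\ref{pr:c}.

For $F\in\E_n$, let $G=\sum_{a=1}^ns_{n-1}\cdots s_aF$, restricted to $z_n\in\Sigma_j$. Let $\partial^+_{j,m}F$ and $\partial^-_{j,m}F$ be the coefficients of $z_n^m$ in the expansions of $G$ at $z_n=\infty$ and at $z_n=0$. They lie in $\E_{n-1}$. Moving the $\psi_j^\pm$ to the right, we obtain in $D$ the finite sum
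\begin{equation}\label{eq:der}
[F,f_{j,l}]=\sum_{r\geq0}\Bigl((\partial^-_{j,l-r}F)\,\theta^-_{j,r}\,C^{r-l}K_{-\alpha_j}-(\partial^+_{j,l+r}F)\,\theta^+_{j,r}\,C^lK_{\alpha_j}\Bigr).
\end{equation}
The operator $\Sym$ in $n$ variables is $\sum_as_{n-1}\cdots s_a$ followed by $\Sym$ in the first $n-1$ variables. Therefore, for $n\geq1$ and either sign,
\begin{equation}\label{eq:crit}
F\in\R\iff\partial^\pm_{j,m}F\in\R\ \text{ for all }j,m.
\end{equation}

Let $F\in R\otimes\E$ be homogeneous for the class and vanish in $D$. If its class is in $\Z\delta$, then $F\in R$, so $F=0$. Otherwise $F$ has no constant term. The right side of \eqref{eq:der} is zero in $D^+\otimes_RL^0$. Its coefficient of $K_{\alpha_j}$ shows that every $\partial^+_{j,l}F$ vanishes in $D$. Induction on the maximal length of the monomials of $F$, with \eqref{eq:crit}, gives $F\in R\otimes\R$.

Conversely, first consider the letters in $J$. For them, the quadratic series are Drinfeld's quadratic relations, which hold in $L^+$. The Serre elements \eqref{eq:serre} vanish in $L^+$, so they lie in $\R$ by the previous paragraph. Their span is stable under symmetric functions. For $k=k'=l=0$, the component on $\Sigma_i^2\times\Sigma_j$ is a non-zero constant. Theorem~\ref{th:rel}, applied to the index set $J$, shows that every element of $\R$ involving only these letters vanishes in $D$.

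Now let $F\in\R_n$ be homogeneous of positive rank. By \eqref{eq:crit} and induction on $n$, all $\partial^\pm_{j,m}F$ vanish in $D$. By \eqref{eq:der}, the image of $F$ commutes with $D^-$, which contains $\Hv^-$. It is zero by Lemma~\ref{le:vec}(iv).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Proposition~\ref{pr:ker}, (U4) holds in $D$, so the homomorphism exists. Let $U^+$, $U^-$ and $U^0$ be the $R$-subalgebras of $U(\X)$ generated respectively by the $e_{i,k}$, by the $f_{i,k}$, and by the $K_\beta$ and $h^\pm$. Relations (U1)--(U3) give $U(\X)=U^+U^0U^-$, and show that $U^0$ maps isomorphically onto $L^0$. By Theorem~\ref{th:rel}, $U^+$ is a quotient of $R\otimes\E/\R$. By Proposition~\ref{pr:ker}, it maps isomorphically onto $D^+$. The same holds for $U^-$, and Lemma~\ref{le:tri} concludes the proof.
\end{proof}

\subsection{Two special cases}
When all weights are $1$, we have $H=\Hv\otimes\C[\h]$, and Proposition~\ref{pr:ker} gives $\Hv=\E/\R$. With Theorem~\ref{th:rel}, this proves the following.

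\begin{corollary}\label{co:curve}
The whole Hall algebra of an unweighted curve is generated by the commuting elements $h\in\h$ and the $e_{\pi,k}$, subject only to the first relation in \eqref{eq:he} and to the vanishing of \eqref{eq:quad} and \eqref{eq:cub}.
\end{corollary}

Now let $\X$ be a weighted projective line. Let $\star\in\Pi$ be the trivial character of $GL_1(\mathbf A)$, and put $I_0=\{\star\}\sqcup J$. Let $(a_{ij})$ be the Cartan matrix of the star-shaped graph on $I_0$ in which $\star$ is joined to each $(x,1)$, and $(x,j)$ to $(x,j+1)$. Let $\mathfrak g$ be the corresponding Kac--Moody algebra.

Through \eqref{eq:dict}, the quantum loop algebra $U_v(L\mathfrak g)$ has generators $K_\beta$, $\lambda^\pm_{i,r}$, $e_{i,k}$ and $f_{i,k}$, for $i\in I_0$. Its relations are (U1)--(U3), written with the scalars $(\lambda_{i,r},\lambda_{j,r})=(v^{ra_{ij}}-v^{-ra_{ij}})/r$, together with Drinfeld's quadratic and Serre relations. The \emph{composition algebra} of $\X$ is the subalgebra of $H$ generated by the $[\cO(k)]$, the $\lambda_{\star,r}$, and the $[S_{x,j}]$ with $p_x>1$ and $j\in\Z/p_x$. By \eqref{eq:Q}, $\exp\sum\lambda_{\star,r}u^r$ is the series $\widehat Q(u)$ of \cite{BK}.

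\begin{corollary}\label{co:line}
For every weighted projective line, $U_v(L\mathfrak g)$ is isomorphic to the double of the composition algebra. The subalgebra generated by the $x^+_{\star,k}$, the $C^{r/2}h_{\star,r}$ with $r\geq1$, and the positive Chevalley generators of the $U_v(\widehat{\mathfrak{sl}}_{p_x})$ is mapped isomorphically onto the composition algebra.
\end{corollary}
\begin{proof}
We can take $e_{\star,k}=\sqrt{q-1}\,[\cO(k)]$. By the proof of Proposition~\ref{pr:c}, for $i,j\in I_0$ the multiset $\Gamma_{ij}$ has one element if $i$ and $j$ are adjacent, and is empty otherwise. Replace $e_{j,k}$ by $u_x^ke_{j,k}$ on each branch, for a suitable $u_x$ of modulus $1$. We may then assume that this element is always $1$. The scalars $(\lambda_{i,r},\lambda_{j,r})$ now have the required values, and \eqref{eq:quad} is Drinfeld's quadratic relation.

Every adjacent pair has the same structure functions as a pair in $\widehat{\mathfrak{sl}}_3$. So the Serre elements lie in $\R$, as in the proof of Proposition~\ref{pr:ker}. By Theorem~\ref{th:rel}, Drinfeld's relations generate the ideal $\R$ for the index set $I_0$. By Proposition~\ref{pr:ker}, there is thus a homomorphism $U_v(L\mathfrak g)\to D$, and it is injective on the $R$-subalgebras generated by the $e_{i,k}$ and by the $f_{i,k}$.

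For fixed $r$, the element $\lambda_{\star,r}$ is the sum of the vectors $\mu_{1,m}$ over all $(x,m)$ with $md_x=r$. The $\lambda_{j,r}$ are proportional to differences of consecutive basis vectors, by \eqref{eq:mu}. So the $\lambda_{i,r}$, $i\in I_0$, are linearly independent, and the homomorphism is injective on the Cartan part. Lemma~\ref{le:tri} shows that it is injective. The currents of a branch and the $K_\beta$ generate the same algebra as the $[S_{x,j}]^\pm$ and the $K_\beta$. This identifies both images.
\end{proof}

Each of the three factors in this proof is a direct summand, as an $R$-module, of the corresponding factor of $D$. So injectivity persists after adjoining $C^{1/2}$, and after setting $C=1$ as in \cite{DJX}. This is Schiffmann's conjecture, with the positive part understood as a subalgebra of $U_v(L\mathfrak g)$. When there is no weighted point, Corollary~\ref{co:line} gives back the theorem of \cite{Kap,BK}.

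\subsection{Concluding remarks}
The cubic relations have a uniform origin. The zeros of $c(y,z)$ either multiply $|y|$ by $q$ or divide it by $v$, and the shortest cycles they form are the triangles. At an edge of a Dynkin diagram, a triangle gives the Serre relation. At a zero of an $L$-function, it gives a relation between Eisenstein series built from three cusp forms. Theorem~\ref{th:main} shows that no longer relation is needed, even in the presence of parahoric ramification.

Like the presentation of \cite{NSS}, ours takes the cusp forms and their $L$-functions as input. We have worked over $\C$ with $v=\sqrt q$, and have not addressed the integral form with generic parameter suggested at the end of \cite{BK}.

\begin{thebibliography}{99}\small
\bibitem{BK} P. Baumann and C. Kassel, \emph{The Hall algebra of the category of coherent sheaves on the projective line}, J. Reine Angew. Math. 533 (2001).
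\bibitem{Beck} J. Beck, \emph{Braid group action and quantum affine algebras}, Comm. Math. Phys. 165 (1994).
\bibitem{BCP} J. Beck, V. Chari and A. Pressley, \emph{An algebraic characterization of the affine canonical basis}, Duke Math. J. 99 (1999).
\bibitem{BP} I. Burban and D. Perniok, \emph{Double Hall algebras and derived equivalences revisited}, arXiv:2608.24331.
\bibitem{BS1} I. Burban and O. Schiffmann, \emph{On the Hall algebra of an elliptic curve, I}, Duke Math. J. 161 (2012).
\bibitem{BS2} I. Burban and O. Schiffmann, \emph{The composition Hall algebra of a weighted projective line}, arXiv:1003.4412.
\bibitem{Dam} I. Damiani, \emph{La $R$-matrice pour les alg\`ebres quantiques de type affine non tordu}, Ann. Sci. \'Ecole Norm. Sup. 31 (1998).
\bibitem{Del} P. Deligne, \emph{La conjecture de Weil, II}, Publ. Math. IH\'ES 52 (1980).
\bibitem{DDF} B. Deng, J. Du and Q. Fu, \emph{A double Hall algebra approach to affine quantum Schur--Weyl theory}, arXiv:1010.4619.
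\bibitem{DJX} R. Dou, Y. Jiang and J. Xiao, \emph{Hall algebra approach to Drinfeld's presentation of quantum loop algebras}, arXiv:1002.1316.
\bibitem{EKP} B. Enriquez, S. Khoroshkin and S. Pakuliak, \emph{Weight functions and Drinfeld currents}, Comm. Math. Phys. 276 (2007).
\bibitem{Fra} D. Fratila, \emph{Cusp eigenforms and the Hall algebra of an elliptic curve}, Compos. Math. 149 (2013).
\bibitem{Hub} A. Hubery, \emph{Symmetric functions and the centre of the Ringel--Hall algebra of a cyclic quiver}, Math. Z. 251 (2005).
\bibitem{JPSS} H. Jacquet, I. Piatetski-Shapiro and J. Shalika, \emph{Rankin--Selberg convolutions}, Amer. J. Math. 105 (1983).
\bibitem{Kap} M. Kapranov, \emph{Eisenstein series and quantum affine algebras}, J. Math. Sci. 84 (1997).
\bibitem{KSV} M. Kapranov, O. Schiffmann and E. Vasserot, \emph{The Hall algebra of a curve}, Selecta Math. 23 (2017).
\bibitem{Laf} L. Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).
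\bibitem{Lin} J.-A. Lin, \emph{Spherical Hall algebras of a weighted projective curve}, arXiv:1410.0896.
\bibitem{Lus} G. Lusztig, \emph{Introduction to quantum groups}, Birkh\"auser, 1993.
\bibitem{Mac} I. G. Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd ed., Oxford, 1995.
\bibitem{Neg1} A. Negu\c t, \emph{Shuffle algebras for quivers and wheel conditions}, arXiv:2108.08779.
\bibitem{Neg2} A. Negu\c t, \emph{Quantum loop groups for symmetric Cartan matrices}, arXiv:2207.05504.
\bibitem{NSS} A. Negu\c t, F. Sala and O. Schiffmann, \emph{Shuffle algebras for quivers as quantum groups}, arXiv:2111.00249.
\bibitem{Sch1} O. Schiffmann, \emph{The Hall algebra of a cyclic quiver and canonical bases of Fock spaces}, Int. Math. Res. Not. (2000).
\bibitem{Sch2} O. Schiffmann, \emph{Noncommutative projective curves and quantum loop algebras}, Duke Math. J. 121 (2004).
\bibitem{Sch3} O. Schiffmann, \emph{Lectures on Hall algebras}, arXiv:math/0611617.
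\bibitem{Sha} J. Shalika, \emph{The multiplicity one theorem for $GL_n$}, Ann. of Math. 100 (1974).
\bibitem{Zel} A. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups, II}, Ann. Sci. \'Ecole Norm. Sup. 13 (1980).
\end{thebibliography}
\end{document}
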